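\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Rep}{Rep}
\newcommand{\Ban}{\mathrm{Ban}^{\rm adm}_G(L)}
\newcommand{\qp}{\mathbb Q_p}
\newcommand{\zp}{\mathbb Z_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\OEE}{\mathcal O_{\mathcal E}}
\newcommand{\gal}{\mathcal G_{\qp}}
\newcommand{\VV}{\mathbf V}
\newcommand{\DD}{\mathbf D}
\newcommand{\PP}{\mathbf P^1}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathcal C}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

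\title[Free lattices, traces and the $p$-adic correspondence]
{Free lattices, traces and the $p$-adic local Langlands correspondence for $\GL_2(\qp)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colmez, Dospinescu and Pa\v{s}k\=unas proved that Colmez's functor matches
absolutely irreducible non-ordinary admissible unitary Banach representations of
$\GL_2(\qp)$ with absolutely irreducible $2$-dimensional representations of the
absolute Galois group of $\qp$. We give a short proof, valid for every $p$.
Residual finiteness and injectivity come from inducing a generic representation
of a free cocompact lattice. Surjectivity comes from a computation of traces on
a single $(\varphi,\Gamma)$-module, and needs no deformation theory.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $p$-adic local Langlands correspondence}

Fix a prime $p$ and a finite extension $L/\qp$. Write $\OO$ for its integers,
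$\varpi$ for a uniformizer and $k=\OO/\varpi$. Put $G=\GL_2(\qp)$ and
$\gal={\rm Gal}(\overline{\mathbb Q}_p/\qp)$. Class field theory identifies
continuous characters $\qp^\times\to\OO^\times$ with characters of $\gal$, the
cyclotomic character $\varepsilon$ being $x\mapsto x|x|$.

We denote by $\Ban$ the category of admissible unitary representations of $G$ on
$L$-Banach spaces. By a lattice in such a representation $\Pi$ we mean an open
bounded $G$-stable $\OO$-submodule $\Theta$. If $\Theta/\varpi$ has finite length,
$\Pi$ is called \emph{residually of finite length}. Those $\Pi$ which have this
property and central character $\delta$ form a category $\Rep_L(\delta)$, on which
Colmez \cite{Co2} has defined an exact covariant functor $\VV$ to finite
dimensional representations of $\gal$. An absolutely irreducible $\Pi$ is
\emph{ordinary} if it occurs as a subquotient in the continuous parabolic
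induction of a unitary character. Our purpose is to give a new proof of the main
theorem of \cite{CDP}.

\begin{thm}\label{main}
Every absolutely irreducible object of $\Ban$ has a central character and is
residually of finite length. The functor $\VV$ gives a bijection from the set of
isomorphism classes of absolutely irreducible non-ordinary objects of $\Ban$ onto
the set of isomorphism classes of absolutely irreducible continuous
$2$-dimensional $L$-representations of $\gal$.
\end{thm}

For $p\geq5$ the theorem goes back to Pa\v{s}k\=unas \cite{Pa1}, after work of
Colmez \cite{Co2} and Kisin \cite{Ki}. Besides classical facts, we rely on the
following results. They are also inputs of \cite{CDP}, and they are stated
precisely in \S\ref{prelim1} and \S\ref{prelim2}.

$\bullet$ The construction and general properties of $\VV$ and of the sheaves
$D\boxtimes_\delta\PP$ \cite{Co1,Co2,CD}, together with the finiteness properties
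of mod $p$ representations of $G$ on which they rest.

$\bullet$ The theorem of Berger and Breuil \cite{BB}, for smooth ramified
principal series only.

$\bullet$ Schur's lemma for Banach representations \cite{DS}.

We use no result of \cite{CDP,CDP2,Pa1,PT}, and we reprove Colmez's existence
theorem. Outside the results just listed, the argument involves no deformation
rings, no blocks or projective envelopes, no reductions of crystalline
representations, and no locally analytic vectors. It has two independent halves.

\subsection{Residual finiteness and injectivity}

\begin{thm}\label{inj}
Let $\Pi\in\Ban$ be absolutely irreducible, with central character $\delta$.

{\rm(i)} $\Pi$ is residually of finite length.

{\rm(ii)} We have $\dim\VV(\Pi)\leq2$, with equality exactly when $\Pi$ is
non-ordinary. In that case $\VV(\Pi)$ is absolutely irreducible, of determinant
$\delta\varepsilon$.

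{\rm(iii)} A non-ordinary $\Pi$ is determined up to isomorphism by $\VV(\Pi)$.
\end{thm}

In \cite{CDP}, part (i) is obtained from polynomial identities in endomorphism
rings of projective envelopes and from the classification of blocks. Another
proof, through Gelfand--Kirillov dimension, is in \cite{DPS}. The determinant is
computed in \cite{CDP} by a long separate argument, which treats trianguline and
non-trianguline representations by different methods. We deduce all three parts
from one identity. Let $\Rep_{\rm tors}(\delta)$ be the category of smooth
$\OO[G]$-modules of finite length with central character $\delta$.

\begin{thm}\label{CH}
If $\pi\in\Rep_{\rm tors}(\delta)$ and $g\in\gal$, then the endomorphism
$$z_g=g+\delta\varepsilon(g)\,g^{-1}$$
of $\VV(\pi)$ commutes with $\gal$.
\end{thm}

This identity is due to Pa\v{s}k\=unas and Tung \cite[th.~1.2]{PT}, extending
\cite{Pa1}, and so is the idea of applying it to Banach representations for all
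$p$. Their paper is the closest predecessor of this half of ours. They work with
projective envelopes and pseudo-deformation rings, and their density argument
needs infinitesimal deformations of the representations of Berger and Breuil.

Our proof starts, like \cite{Pa2}, by placing $\pi$ in the reduction of an
admissible Banach representation $\Omega$. What is new is the choice of $\Omega$.
We induce it from a finite dimensional representation of a \emph{free} cocompact
lattice. Freeness allows us to take this representation generic, and a generic
representation is unitary for a suitable isomorphism $\overline L\cong\mathbb C$.
The smooth vectors of $\Omega$ are then semisimple, as they are in Emerton's
global density argument \cite{Em2}, and no deformation has to be considered.

\subsection{Surjectivity}

By Colmez's construction, surjectivity reduces to the following statement, whose
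notation is recalled in \S\ref{prelim2}.

\begin{thm}\label{stable}
Let $D$ be an \'etale $(\varphi,\Gamma)$-module, free of rank $2$ over $\OEE$, and
let $\delta=\varepsilon^{-1}\det D$. Then $D^\natural\boxtimes_\delta\PP$ is a
$G$-stable submodule of $D\boxtimes_\delta\PP$.
\end{thm}

The proof in \cite{Co2}, following a suggestion of Kisin, checks this for
trianguline $D$ and then uses the Zariski density of such points in deformation
spaces. Density was proved in stages by Colmez, Kisin, B\"ockle and Chenevier. The
last case, for $p=2$, required finding the irreducible components of a singular
deformation space \cite{CDP2}. Both \cite{CDP} and \cite{PT} quote the outcome.

We argue with $D$ alone. The module $D^{\psi=0}$ carries a symplectic form, and
the point is that its submodules $\CC^\alpha=(1-\alpha\varphi)D^{\psi=\alpha}$ are
isotropic. In rank $2$ the obstruction is the polar part of a single Laurent
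series $f$. Tate's description of residues as traces \cite{Ta} turns the polar
part of $f'/f$ into traces of elements of $\Gamma$, and these vanish for formal
reasons. The form and the modules $\CC^\alpha$ are Colmez's \cite{Co1,Co2}. The
integrality of $f$ was known as a \emph{consequence} of theorem~\ref{stable}, and
Nakamura \cite{Na} used it to construct Kato's local $\varepsilon$-isomorphism in
rank $2$. To our knowledge the direct proof is new.

\section{Residual finiteness and injectivity}

\subsection{Overview of the proof}

After recalling what we need about $\VV$, we construct $\Omega$ in \S\ref{free}.
In \S\ref{density} we show that ramified principal series span a dense subspace
of it. On their completions theorem~\ref{CH} is the Cayley--Hamilton theorem, and
the general case follows. In \S\ref{faithful} we lift Galois endomorphisms of
$\VV(\pi)$ to $\pi$. Schur's lemma then makes $z_g$ a scalar for an absolutely
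irreducible $\Pi$, before any finiteness is known, and theorem~\ref{inj} becomes
linear algebra.

\subsection{Preliminaries}\label{prelim1}

Let $B$ be the upper triangular subgroup of $G$ and $Z$ the centre. Put
$K=\GL_2(\zp)$, $G'=\SL_2(\qp)$, $t=\mat p001$ and $w=\mat0110$. The group $G'$
is perfect and has no proper subgroup of finite index.

Let $\OEE$ be the $p$-adic completion of $\OO[[T]][T^{-1}]$ and let
$\Gamma=\{\sigma_a:a\in\zp^\times\}$, with $\varphi(T)=(1+T)^p-1$ and
$\sigma_a(T)=(1+T)^a-1$. An \'etale $(\varphi,\Gamma)$-module $D$ over $\OEE$ is
given its weak topology, and $\psi$ denotes the usual left inverse of $\varphi$.
For each unitary character $\delta$, Colmez \cite[\S II.1]{Co2} attaches to $D$ a
$G$-equivariant sheaf on $\PP=\PP(\qp)$. Its global sections
$D\boxtimes_\delta\PP$ form a topological $G$-module with central character
$\delta$, functorial in $D$. The sections supported on $\zp$ are identified with
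$D$, so that $D\boxtimes_\delta\PP=D\oplus wtD$ topologically. On $D$, the matrices
$t$, $\mat a001$ and $\mat1b01$, for $a\in\zp^\times$ and $b\in\zp$, act as
$\varphi$, $\sigma_a$ and $(1+T)^b$, and
$$\Res_{i+p^m\zp}=(1+T)^i\varphi^m\psi^m(1+T)^{-i}.$$

In \cite[ch.~IV]{Co2} an exact contravariant functor $\DD$ is defined from
$\Rep_{\rm tors}(\delta)$ to torsion \'etale $(\varphi,\Gamma)$-modules. The finite
Galois module $\VV(\pi)$ is the Cartier dual of the one attached to $\DD(\pi)$ by
Fontaine's equivalence. The functor $\VV$ commutes with finite extensions of $L$,
and $\VV(\pi\otimes\eta\circ\det)=\VV(\pi)\otimes\eta$. For a lattice $\Theta$ in
$\Pi\in\Rep_L(\delta)$, the module $\VV(\Theta)=\varprojlim\VV(\Theta/\varpi^n)$ is
finite free over $\OO$, its reduction mod $\varpi^n$ is $\VV(\Theta/\varpi^n)$, and
$\VV(\Pi)=\VV(\Theta)[1/p]$. We quote the next two propositions.

\begin{prop}\label{colmez}
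{\rm(i)} Every $\pi\in\Rep_{\rm tors}(\delta)$ is admissible, and is the cokernel
of a map $\cInd_{KZ}^GW'\to\cInd_{KZ}^GW$ with $W$ and $W'$ finite. Every admissible
smooth $\OO$-torsion representation with central character $\delta$ is the union
of its subrepresentations of finite length.

{\rm(ii)} For $\pi\in\Rep_{\rm tors}(\delta)$, with Pontryagin dual $\pi^\vee$,
there is a continuous $G$-equivariant map
$\beta:\pi^\vee\to\DD(\pi)\boxtimes_{\delta^{-1}}\PP$, natural in $\pi$, with finite
kernel and open image.

{\rm(iii)} If $\chi_1,\chi_2$ are unitary characters, the continuous induction
$\Ind_B^G(\chi_2\otimes\chi_1\varepsilon^{-1})$ is residually of finite length, and
$\VV$ sends it to $\chi_1$.
\end{prop}

For (i), which rests on \cite{BL,Br}, see \cite[ch.~III]{Co2} and
\cite[th.~2.3.8]{Em1}. For (ii) and (iii), see \cite[\S IV.4]{Co2} and
\cite[ch.~III]{CD}. By (ii), $\VV(\pi)=0$ if and only if $\pi$ is finite.

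\begin{prop}\label{BB}
Let $\tau$ be the smooth induction $\Ind_B^G(\chi_1\otimes\chi_2)$, where
$\chi_1/\chi_2$ is ramified and $\delta=\chi_1\chi_2$ is unitary. Suppose that
$\tau$ has a $G$-invariant norm. Then, after a finite extension of $L$, its
universal unitary completion $\widehat\tau$ lies in $\Rep_L(\delta)$, and
$\VV(\widehat\tau)$ either has dimension $1$, or has dimension $2$ and determinant
$\delta\varepsilon$.
\end{prop}

Indeed, the existence of a norm forces $-1\leq v_p(\chi_1(p))\leq0$. At the two
endpoints $\tau$ is isomorphic to the smooth induction of a unitary character, and
$\widehat\tau$ is the continuous induction. In between, this is the weight $2$ case
of \cite[\S\S4--5]{BB}, in the form given in \cite[th.~IV.4.12]{Co2}. A smooth
principal series with $\chi_1/\chi_2$ ramified is irreducible, and we simply call
it \emph{ramified}.

Finally, $\Ban$ is abelian and its morphisms have closed image. The duals of its
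lattices are finitely generated over $\OO[[K]]$, and closed subrepresentations of
$\Pi$ correspond to $G$-stable $\OO[[K]][1/p]$-submodules of the dual of $\Pi$
\cite{ST}. If $\Pi$ is absolutely irreducible, then $\End^{\rm cont}_G(\Pi)=L$ by
\cite[th.~1.1]{DS}. In particular $\Pi$ has a central character.

\subsection{Induction from a free lattice}\label{free}

The group ${\rm PGL}_2(\qp)$ has discrete cocompact subgroups which are free of
finite rank \cite{Ih}. Lift one of them to a subgroup $\Sigma$ of $G$. It acts
freely on $G/KZ$, with finitely many orbits. The next lemma is a linear version of
M.~Hall's method of completing partial actions of a free group \cite{Ha}.

\begin{lem}\label{hall}
Let $\pi\in\Rep_{\rm tors}(\delta)$ be killed by $\varpi^n$, and put
$A=\OO/\varpi^n$. There is a representation $\bar\rho:\Sigma\to\GL_m(A)$ such that
$\pi$ embeds in the smooth induction $\Ind_{\Sigma Z}^G(\bar\rho\otimes\delta)$.
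\end{lem}

\begin{proof}
As a $\Sigma$-module, $\cInd_{KZ}^GW$ is a finite sum of copies of
$\OO[\Sigma]\otimes_\OO W$. So $\pi$ is finitely presented over $A[\Sigma]$, by
proposition~\ref{colmez}(i). Choose a finite generating set $S$ containing $\pi^H$,
where $H$ is an open pro-$p$ subgroup of $G$, and a finite set of defining
relations. Let $M\subset\pi$ be the finite $A$-module spanned by $S$ and the vectors
$uv$, where $v\in S$ and $u$ is a terminal segment of a word occurring in one of the
relations. Choose an embedding $\iota:M\to A^m$.

Any two embeddings of a finite $A$-module in $A^m$ differ by an automorphism of
$A^m$. Indeed, $A$ is self-injective, so both extend to the injective hull, and the
images of the extensions have free complements of equal rank. For each free
generator $s$ of $\Sigma$ we can therefore choose $\bar\rho(s)\in\GL_m(A)$ such that
$\bar\rho(s)\iota(x)=\iota(sx)$ for all $x\in M\cap s^{-1}M$. Induction on the length
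of $u$ gives $\bar\rho(u)\iota(v)=\iota(uv)$ for $u,v$ as above. Hence $\iota|_S$
respects the relations, and extends to a $\Sigma$-equivariant map
$\lambda:\pi\to A^m$. The $G$-map $v\mapsto(g\mapsto\lambda(gv))$ is injective on
$\pi^H$, and therefore injective.
\end{proof}

\begin{lem}\label{unitary}
There are a lift $\rho:\Sigma\to\GL_m(\OO)$ of $\bar\rho$ and a field isomorphism
$\overline L\cong\mathbb C$ which carries $\rho(\Sigma)$ into the unitary group
${\rm U}(m)$.
\end{lem}

\begin{proof}
Let $r$ be the rank of $\Sigma$. Residue classes in $\OO$ are uncountable, so we can
lift the images of the generators to $r$ matrices whose $rm^2$ entries are
algebraically independent over $\mathbb Q$. The connected real analytic manifold
${\rm U}(m)^r$ is Zariski dense in ${\rm M}_m(\mathbb C)^r$, so a nonzero polynomial
vanishes only on a subset of measure zero. Hence some point of ${\rm U}(m)^r$ also
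has algebraically independent entries. Complete the two families of entries to
transcendence bases of $\overline L$ and $\mathbb C$. Both bases have the cardinality
of the continuum, so some isomorphism takes the first family to the second.
\end{proof}

Assume now that $\delta$ has finite order, and let
$$\Omega=\{F:G\to L^m\text{ continuous}:\ F(zsg)=\delta(z)\rho(s)F(g)
\text{ for }z\in Z,\ s\in\Sigma\},$$
with the supremum norm and the action of $G$ by right translation. As a
representation of $K$, it is a finite sum of copies of the space $C_\delta(K)$ of
continuous functions on $K$ with central character $\delta$. Thus $\Omega\in\Ban$,
the space $\Omega^{\rm sm}$ of smooth vectors is dense, and the unit ball $\Omega^0$
satisfies $\Omega^0/\varpi^n=\Ind_{\Sigma Z}^G(\bar\rho\otimes\delta)$. By
lemma~\ref{unitary}, integration over $\Sigma Z\backslash G$ gives an invariant
positive definite hermitian form on the admissible smooth representation
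$\Omega^{\rm sm}\otimes_L\overline L$. \emph{This representation is therefore
semisimple.}

\subsection{Density}\label{density}

The sum of the ramified principal series contained in
$\Omega^{\rm sm}\otimes_L\overline L$ is stable under ${\rm Gal}(\overline L/L)$. So
it equals $Y\otimes_L\overline L$ for a $G$-stable subspace $Y$ of $\Omega$.

\begin{lem}\label{dense}
$Y$ is dense in $\Omega$.
\end{lem}

\begin{proof}
Let $\chi:\zp^\times\to\overline L^\times$ be a character of finite order such that
$\theta=\delta\chi^{-2}$ has conductor $p^j>1$, and let $\phi$ be a function on
$\zp/p^j$. For $g=\mat abcd\in K$ put
$$F_{\chi,\phi}(g)=\delta(a)\,\chi(a^{-2}\det g)\,\phi(c/a)\quad
\text{if }a\in\zp^\times,$$
and $F_{\chi,\phi}(g)=0$ otherwise. The subgroup of $K$ defined by
$c\equiv0\bmod p^j$ acts on $F_{\chi,\phi}$, and on its left translates, through the
character $\theta(a)\chi(\det)$. An irreducible smooth representation of $G$
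containing this character is a ramified principal series \cite[\S A.2]{He}. By
semisimplicity these functions, placed in any summand $C_\delta(K)$ of $\Omega$,
belong to $Y\otimes_L\overline L$.

Let $\mu$ be a continuous linear form on $\Omega$ which kills $Y$. On each summand,
its values on the functions $\delta(a)\Phi(a^{-2}\det g,c/a)$ supported on
$\{a\in\zp^\times\}$ define a measure $\nu$ on $\zp^\times\times\zp$. For a fixed
locally constant $\phi$, we have $\nu(\chi\otimes\phi)=0$ for all but finitely many
$\chi$ of finite order. A nonzero element of $\OO[[T]]$ has finitely many zeros in
the open unit disc, so $\nu=0$. The same argument applies to the left translates of
these functions by $w$. The two families span the vectors of $C_\delta(K)$ fixed by
$\mat1{\zp}01$, since such a vector depends only on $a$, $c$ and $\det g$.

Hence the closure of $Y$ contains all vectors fixed by $\mat1{\zp}01$. Every smooth
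vector is a translate of one of these by a power of $t$. So the closure contains
$\Omega^{\rm sm}$, which is dense.
\end{proof}

\subsection{Proof of theorem \ref{CH}}

We may enlarge $L$. Then $\delta$ is the product of a character of finite order and
the square of a unitary character, so after twisting we may assume that $\delta$ has
finite order. Embed $\pi$ in $\Omega^0/\varpi^n$ as in \S\ref{free}. By
lemma~\ref{dense}, a finite set of generators of $\pi$ lifts to $Y\cap\Omega^0$.
After enlarging $L$ again, these lifts lie in a finite sum of ramified principal
series $\tau_i\subset\Omega$.

Let $\Xi$ be the image of $\bigoplus_i\widehat\tau_i\to\Omega$. It is closed and
belongs to $\Rep_L(\delta)$. If $\Xi^0=\Xi\cap\Omega^0$, then
$\pi\subset\Xi^0/\varpi^n$. By proposition~\ref{BB} and the Cayley--Hamilton theorem,
$z_g$ is a scalar on each $\VV(\widehat\tau_i)$. So it commutes with $\gal$ on the
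quotient $\VV(\Xi)$ of $\bigoplus_i\VV(\widehat\tau_i)$, hence on $\VV(\Xi^0)$, and
hence on $\VV(\pi)\subset\VV(\Xi^0)/\varpi^n$.\qed

\subsection{From Galois modules back to $G$}\label{faithful}

Using proposition~\ref{colmez}(i), extend $\VV$ by direct limits to admissible smooth
$\OO$-torsion representations with central character $\delta$. The extension is
exact, with values in discrete Galois modules. Let $J$ be the augmentation ideal of
$\OO[G']$. Since $G'$ is perfect, $J^2=J$. The following lemma is a variant of the
equivalence of categories in \cite[ch.~III]{CD}.

\begin{lem}\label{full}
Let $\pi,\pi_1,\pi_2$ be such representations.

{\rm(i)} Every Galois submodule of $\VV(\pi)$ is $\VV(\pi_0)$ for some
subrepresentation $\pi_0\subset\pi$.

{\rm(ii)} If $J\pi_1=\pi_1$ and $\pi_2^{G'}=0$, then
$\Hom_G(\pi_1,\pi_2)=\Hom_{\gal}(\VV(\pi_1),\VV(\pi_2))$.
\end{lem}

\begin{proof}
Suppose first that the representations have finite length. Note that a torsion
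$(\varphi,\Gamma)$-module is generated over $\OEE$ by any open subgroup.

(i) A quotient of $\VV(\pi)$ corresponds to a sub-$(\varphi,\Gamma)$-module
$D'\subset\DD(\pi)$. The closed $G$-stable module
$\beta^{-1}(D'\boxtimes_{\delta^{-1}}\PP)$ is the dual of a quotient $\pi/\pi_0$. Its
image under $\beta$ is open in $D'\boxtimes_{\delta^{-1}}\PP$ and, by naturality, in
$\DD(\pi/\pi_0)\boxtimes_{\delta^{-1}}\PP$. Applying $\Res_{\zp}$, we see that $D'$ and
$\DD(\pi/\pi_0)$ have an open subgroup in common. So they are equal.

(ii) The hypotheses imply that $\pi_1$ has no nonzero finite quotient and that $\pi_2$
has no nonzero finite subrepresentation. Thus $\beta$ is injective on $\pi_1^\vee$, and
$\pi_2^\vee$ has no proper open $G$-stable submodule. Let $f:\DD(\pi_2)\to\DD(\pi_1)$
be a morphism. The inverse image of $\beta(\pi_1^\vee)$ under $f\circ\beta$ is open and
$G$-stable, so it is all of $\pi_2^\vee$. Hence there is a unique $h:\pi_1\to\pi_2$ with
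$\beta\circ h^\vee=f\circ\beta$. As $\beta$ has open image, this equation is equivalent
to $\DD(h)=f$.

In general, for (i), intersect the given submodule with $\VV(\pi')$ for each
$\pi'\subset\pi$ of finite length, and add up the resulting subrepresentations. For
(ii), write $\pi_1$ as the union of the $J\pi'$ with $\pi'\subset\pi_1$ of finite
length. These satisfy $J(J\pi')=J\pi'$, and a Galois map sends $\VV(J\pi')$ into
$\VV(\pi'')$ for some $\pi''\subset\pi_2$ of finite length. The maps given by the first
case glue, by uniqueness.
\end{proof}

\begin{lem}\label{lattice}
Let $\Pi\in\Ban$ be irreducible and infinite dimensional, with a central character.
There is a lattice $\Theta$ such that $\pi=\Pi/\Theta$ satisfies $\pi^{G'}=0$ and
$J\pi=\pi$. Every proper subrepresentation of $\pi$ is killed by a power of $p$.
\end{lem}

\begin{proof}
Start with any lattice $\Theta$. The dual of a proper subrepresentation of $\pi$ is a
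proper quotient of $\pi^\vee\cong\Hom_\OO(\Theta,\OO)$. It is torsion because $\Pi$ is
irreducible, and it is finitely generated over $\OO[[K]]$. This gives the last
assertion.

If $G'$ acted trivially on $\pi$, the open subgroup $ZG'$ would act by a character, and
$\pi[\varpi]\cong\Theta/\varpi$ would be finite by admissibility. This is excluded. So
$J\pi$ is nonzero, and being divisible it equals $\pi$. Also $\pi^{G'}$ is proper, so
its inverse image in $\Pi$ is a lattice. Replace $\Theta$ by this lattice. The new
quotient $\pi/\pi^{G'}$ has no $G'$-invariants because $J^2=J$.
\end{proof}

Since $\Theta=\Hom_\OO(L/\OO,\Pi/\Theta)$, we have
$\Hom_G(\Pi_1/\Theta_1,\Pi_2/\Theta_2)=\Hom_G(\Theta_1,\Theta_2)$ for any two lattices.
For $\Pi\in\Rep_L(\delta)$ we also have $\VV(\Pi/\Theta)=\VV(\Pi)/\VV(\Theta)$.

\begin{cor}\label{same}
If $\Pi_1,\Pi_2\in\Rep_L(\delta)$ are irreducible and
$\VV(\Pi_1)\cong\VV(\Pi_2)\neq0$, then $\Pi_1\cong\Pi_2$.
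\end{cor}

\begin{proof}
Both are infinite dimensional. Choose lattices as in lemma~\ref{lattice}. A multiple of
the isomorphism gives a nonzero map $\VV(\Pi_1/\Theta_1)\to\VV(\Pi_2/\Theta_2)$, and
lemma~\ref{full}(ii) yields a nonzero map $\Pi_1\to\Pi_2$.
\end{proof}

\subsection{Proof of theorem \ref{inj}}

If $\Pi$ is finite dimensional, $G'$ acts trivially on each finite module
$\Theta/\varpi^n$. Then $\Pi$ is a character, so it is ordinary, and $\VV(\Pi)=0$. Assume
from now on that $\Pi$ is infinite dimensional. Take $\pi=\Pi/\Theta$ as in
lemma~\ref{lattice} and put $W=\VV(\pi)$. This module is divisible, and it is nonzero
since $G'$ acts nontrivially on $\pi$. Lemmas \ref{full}(i) and \ref{lattice} give:
\begin{equation}\label{simple}
\text{the only nonzero divisible Galois submodule of $W$ is $W$.}
\end{equation}
By lemma~\ref{full}(ii) and Schur's lemma, $\End_{\gal}(W)=\End_G(\Theta)=\OO$. So
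theorem~\ref{CH} shows that each $z_g$ acts on $W$ as an element of $\OO$. The map
$g\mapsto z_g-g=\delta\varepsilon(g)g^{-1}$ reverses products, and hence in $\End_\OO(W)$
\begin{equation}\label{clifford}
g^2=z_g\,g-\delta\varepsilon(g),\qquad gh+hg=z_h\,g+z_g\,h+z_{gh}-z_gz_h.
\end{equation}

(i) The group $\gal$ has a finite set $g_1,\dots,g_r$ of topological generators
\cite[th.~7.4.1]{NSW}. By \eqref{clifford}, the $2^r$ products $g_{i_1}\cdots g_{i_s}$
with $i_1<\dots<i_s$ span an $\OO$-subalgebra of $\End_\OO(W)$ containing the
$g_i^{\pm1}$. Take a copy of $L/\OO$ in $W$ and add up its images under these products.
The sum is divisible. It is stable under a dense subgroup of $\gal$, hence under $\gal$.
By \eqref{simple} it is $W$, so $W[\varpi]=\VV(\pi[\varpi])$ is finite.

Choose $\pi'\subset\pi[\varpi]$ of finite length with $\VV(\pi')=W[\varpi]$. The quotient
$\pi[\varpi]/\pi'$ is killed by $\VV$, so $G'$ acts trivially on it. Being admissible with
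a central character, it is finite. Thus $\Theta/\varpi\cong\pi[\varpi]$ has finite length.

(ii) Now $V=\VV(\Pi)$ is defined and nonzero. It is irreducible by \eqref{simple}, and
absolutely so because the same argument applies over any finite extension of $L$. By
Burnside's theorem $\gal$ spans $\End_L(V)$. The second relation in \eqref{clifford}
holds on $V$, and by bilinearity it gives $x^2\in Lx+L$ for every $x\in\End_L(V)$.
Therefore $\dim V\leq2$.

Suppose that $\dim V=2$. By Cayley--Hamilton, $(\delta\varepsilon(g)-\det g)g^{-1}$ is a
scalar on $V$. So $\det g=\delta\varepsilon(g)$ whenever $g$ is not a scalar on $V$. Such
elements form the complement of a proper subgroup, hence generate $\gal$, and
$\det V=\delta\varepsilon$. By proposition~\ref{colmez}(iii), $\Pi$ is not ordinary.

Suppose that $\dim V=1$. By proposition~\ref{colmez}(iii), there is a unitary principal
series with central character $\delta$ whose image under $\VV$ is $V$. One of its
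irreducible subquotients also has image $V$, and is isomorphic to $\Pi$ by
corollary~\ref{same}. So $\Pi$ is ordinary.

(iii) By (ii), $\VV(\Pi)$ determines $\delta$. Corollary~\ref{same} then applies.\qed

\section{Surjectivity of the functor $\Pi\mapsto\VV(\Pi)$}

\subsection{Preliminaries}\label{prelim2}

Let $D$ and $\delta$ be as in theorem~\ref{stable}. We put $N=D^{\psi=0}$, the module of
sections supported on $\zp^\times$, and we write $D_n=D/\varpi^n$ and $N_n=N/\varpi^n$.
The facts recalled here do not depend on theorem~\ref{stable}.

\subsubsection{The module $D^\natural\boxtimes_\delta\PP$}
By \cite[ch.~II]{Co1}, the module $D_n^{\rm nr}=\bigcap_m\varphi^m(D_n)$ is finite, and
$D_n$ has a smallest $\psi$-stable compact open $\OO[[T]]$-submodule $D_n^\natural$. It is
stable under $\Gamma$. One sets $D^\natural=\varprojlim D_n^\natural$ and
$$D^\natural\boxtimes_\delta\PP=\{z\in D\boxtimes_\delta\PP:\
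\Res_{\zp}(t^mz)\in D^\natural\text{ for all }m\geq0\},$$
and similarly for $D_n$. These modules are stable under $B$. The following is part of the
general theory of $G$-compatible pairs \cite[ch.~III]{CD}, which is valid in any rank.

\begin{prop}\label{compatible}
If $D^\natural\boxtimes_\delta\PP$ is $G$-stable, then
$(D\boxtimes_\delta\PP/D^\natural\boxtimes_\delta\PP)[1/p]$ belongs to $\Rep_L(\delta)$, and
$\VV$ sends it to the Galois representation attached to $D[1/p]$.
\end{prop}

\subsubsection{Duality}
Identify $\wedge^2D$ with $\OEE\frac{dT}{1+T}\otimes\delta$, and put
$[x,y]={\rm res}_{T=0}(\sigma_{-1}x\wedge y)$ for $x,y\in D$. By \cite[\S II.1]{Co2}, this
extends to a continuous pairing on $D\boxtimes_\delta\PP$ which is perfect modulo each
$\varpi^n$, makes sections with disjoint supports orthogonal, and satisfies
$$[gx,gy]=\delta(\det g)[x,y]\qquad(g\in G).$$
Applying $\sigma_{-1}$ inside the residue gives $[y,x]=-\delta(-1)[x,y]$. If $\dagger$ denotes
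the adjoint on $D$ or $D_n$, then $\varphi^\dagger=\delta(p)\psi$ and
$\sigma_a^\dagger=\delta(a)\sigma_a^{-1}$.

For $x,y\in N$ put $\langle x,y\rangle=[wx,y]$. This form is perfect on each $N_n$, and we
denote its adjoint by $*$. We have $\det w=-1$ and $w\sigma_a=\delta(a)\sigma_a^{-1}w$, and $w$
acts on $\zp^\times$ by inversion. Hence
\begin{equation}\label{form}
\langle y,x\rangle=-\langle x,y\rangle,\qquad\sigma_a^*=\sigma_a,\qquad
(\Res_{i+p^m\zp})^*=\Res_{i^{-1}+p^m\zp}
\end{equation}
for $a,i\in\zp^\times$ and $m\geq1$.

\subsubsection{The action of $\Gamma$}
Write $\Gamma=\Delta\times\gamma_0^{\zp}$ with $\Delta$ finite, and let $S=\gamma_0-1$. Put
$\Lambda=\OO[[\Gamma]]=\OO[\Delta][[S]]$, and let $\FF$ be the $p$-adic completion of
$\Lambda[S^{-1}]$. By \cite[\S III.4]{Co1}, the action of $\Gamma$ makes $N$ a topological
$\FF$-module isomorphic to $\FF^2$.

\subsection{Overview of the proof}

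In \S\ref{traces} we prove two identities for traces on $D_n$. In \S\ref{iso} we combine them
to show that, for generic $\alpha$, every $\gamma\neq1$ in $\Gamma$ has regularized trace zero
on $\CC^\alpha$, and we deduce that $\CC^\alpha$ is isotropic. In \S\ref{end} we let $\alpha$
vary, and find that a small open submodule of $D_n$ generates an isotropic $G$-submodule of
$D_n\boxtimes_\delta\PP$. An open isotropic submodule is compact, and this is enough to conclude.

\subsection{Traces}\label{traces}

Fix $n$ and put $A=\OO/\varpi^n$. We recall Tate's formalism \cite{Ta} for a topological
$A$-module isomorphic to $A((T))^d$, such as $D_n$ or $N_n$. All operators are $A$-linear and
continuous.

Call $F$ \emph{small} if its kernel is open and its image is relatively compact. Small
operators form a two-sided ideal. For small $F$, choose compact open submodules $M''\subset M'$,
both with $A$-free quotient, such that $F$ kills $M''$ and has image in $M'$. The trace of $F$ on
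the finite free module $M'/M''$ does not depend on the choices, and is denoted by $\Tr F$. It is
also the sum of the diagonal entries of $F$ in the standard topological basis. For any operator
$g$ we have $\Tr(gF)=\Tr(Fg)$, since both equal the finite sum $\sum g_{ij}F_{ji}$. Passing to
the orthogonals of $M'$ and $M''$ shows that $F$ has the same trace as its adjoint for a perfect
pairing.

Call $P$ a \emph{truncation} if its image is relatively compact and it is the identity on an
open submodule. The difference of two truncations is small. So is the commutator $gP-Pg$ of a
truncation with any operator; we write it $\{g,P\}$. If $P$ is a truncation of $D_n$, so are
$\psi P\varphi$ and $1-P^\dagger$.

Fix $\gamma=\sigma_a$ with $a\neq1$, and $m\geq1$ with $a\not\equiv1\bmod p^m$. Put
$e_i=\Res_{i+p^m\zp}$, where $i$ always runs over $(\mathbb Z/p^m)^\times$. Then
$$1=\varphi\psi+\sum_ie_i,\qquad\gamma e_i=e_{ai}\gamma,\qquad e_i\gamma e_i=0.$$
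The last relation shows that $e_i\gamma Pe_i$ is small for every truncation $P$.

\begin{lem}\label{lefschetz}
For every truncation $P$ of $D_n$,
$$\Tr\bigl(\gamma(P-\psi P\varphi)\bigr)=\sum_i\Tr(e_i\gamma Pe_i).$$
\end{lem}

\begin{proof}
Let $f\in A((T))$ be such that $\gamma(f)-f$ is invertible, and let $h_f$ be its inverse. Put
$\tau_f(P)=\Tr(h_f\gamma\{f,P\})$. For small $F$ and $h\in A((T))$, cyclicity of the trace gives
\begin{equation}\label{cyc}
\Tr(h\gamma\{f,F\})=\Tr\bigl(h\,(\gamma(f)-f)\,\gamma F\bigr).
\end{equation}
In particular $\tau_f(P)-\tau_f(P')=\Tr(\gamma(P-P'))$ for two truncations $P,P'$. If $g$ is
another such series, then $\{f,\{g,P\}\}=\{g,\{f,P\}\}$, and \eqref{cyc} with $h=h_fh_g$ gives
$\tau_g(P)=\tau_f(P)$. We may therefore write $\tau(P)$.

Take $g=(1+T)^{p^{m-1}}$ and $f=\varphi(g)$. These are allowed, since $\gamma(g)-g$ is nonzero
mod $\varpi$. Inserting $1=\varphi\psi+\sum e_i$ in the trace, we get
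$$\tau(P)=\Tr(\psi h_f\gamma\{f,P\}\varphi)+\sum_i\Tr(e_ih_f\gamma\{f,P\}e_i).$$
As $h_f=\varphi(h_g)$, the first term is $\Tr(h_g\gamma\{g,\psi P\varphi\})=\tau(\psi P\varphi)$.
The series $f$ and $h_f$ lie in $\varphi^m(A((T)))$, so they commute with the $e_i$. The term of
index $i$ is thus $\Tr(h_f\gamma\{f,e_{i/a}Pe_i\})$, which equals $\Tr(e_i\gamma Pe_i)$ by
\eqref{cyc}.
\end{proof}

Choose a basis of $D_n$ over $A((T))$ and let $M_j=T^jA[[T]]^2\subset D_n$. Since
$\varphi(T)\equiv T^p\bmod p$ and $p$ is nilpotent in $A$, there is $c\geq1$ such that
$$\varphi(M_j)\subset M_{pj-c},\qquad\gamma(M_j)\subset M_{j-c}\qquad\text{for all }j\in\mathbb Z.$$
Let $\alpha\in\OO^\times$ and $u=1-\alpha\varphi$. For $j\geq3c$ we have
$\varphi(M_j)\subset M_{j+2c}$. So $u$ is a topological automorphism of $M_j$ which induces the
identity on $M_j/M_{j+2c}$. In particular $u$ is an open map.

\begin{lem}\label{conj}
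Let $r$ be an operator on $D_n$ with $ru=1$. If $Q$ is a truncation, then so is $uQr$, and
$\Tr(\gamma(uQr-Q))=0$.
\end{lem}

\begin{proof}
The first assertion holds because $u$ is open. Since $u$ commutes with $\gamma$, we have
$\Tr(\gamma uFr)=\Tr(\gamma F)$ for small $F$. So the trace in question does not depend on $Q$.
Take $j=4c$, let $Q$ be the projection onto $M_j$ which deletes the terms of degree $<j$, and put
$F=uQr-Q$. Then $F$ has image in $M_j$ and kills $M_j$. It maps $M_{j-c}$ into $M_{j+c}$, because
$u$ and $r$ induce the identity on $M_{j-c}/M_{j+c}$. Thus $F\gamma$ maps $D_n$ into $M_j$, maps
$M_j$ into $M_{j+c}$, and kills $M_{j+c}$. Its trace, computed on $M_j/M_{j+c}$, is zero.
\end{proof}

\subsection{The modules $\CC^\alpha$}\label{iso}

For $\alpha\in\OO^\times$ put
$$u=1-\alpha\varphi,\qquad v=\psi u=\psi-\alpha,\qquad
u'=-\alpha^{-1}v^\dagger=1-(\alpha\delta(p))^{-1}\varphi,$$
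and let $\CC^\alpha=u(\ker v)=uD\cap N$. Call $\alpha$ \emph{generic} if $u$ and $u'$ are
injective on $D_1$. We assume in this subsection that $\alpha$ is generic.

Then $u$ and $u'$ are injective on $D_n$, with open image and $A$-free cokernel. So they have
left inverses, and any left inverse is continuous. Taking the adjoint of a left inverse of
$v^\dagger$, we get an operator $s$ on $D_n$ with $vs=1$. Let $Q$ be a truncation of $D_n$. Apply
lemma~\ref{conj} to $u'$, $1-Q^\dagger$ and $\gamma^{-1}$, and take adjoints. This shows that
\begin{equation}\label{dual}
Q_1=1-s(1-Q)v\ \text{ is a truncation, and }\ \Tr(\gamma(Q_1-Q))=0.
\end{equation}
The kernel of $v$ on $D_n$ is fixed by $Q_1$, so it is compact.

\begin{lem}\label{basis}
We have $\CC^\alpha/\varpi^n=uD_n\cap N_n$ for all $n$. Moreover
$\CC^\alpha=\Lambda c_1\oplus\Lambda c_2$ for some basis $c_1,c_2$ of $N$ over $\FF$.
\end{lem}

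\begin{proof}
The map $v$ is onto on $D_1$, hence on $D$. The $\Gamma$-equivariant exact sequence
\begin{equation}\label{seq}
0\longrightarrow\CC^\alpha\xrightarrow{\ u^{-1}\ }D\xrightarrow{\ v\ }D\longrightarrow0
\end{equation}
remains exact mod $\varpi^n$, which gives the first assertion. In particular $\CC^\alpha/\varpi$ is
a compact open $k[[S]]$-submodule of the finite dimensional $k((S))$-vector space $N_1$. By
Nakayama's lemma, $\CC^\alpha$ is finite free over $\OO[[S]]$ and $\FF\otimes_\Lambda\CC^\alpha=N$.
If $p$ is odd, $\Lambda$ is a product of copies of $\OO[[S]]$, and we are done.

If $p=2$, then $\Delta=\{1,\sigma_{-1}\}$. The element $T/(T+\sigma_{-1}T)$ of $\OEE$ has trace $1$,
so $D$ is cohomologically trivial for $\Delta$. By \eqref{seq} so is $\CC^\alpha$, and hence so is
its quotient by the regular sequence $(\varpi,S)$. This quotient has dimension $4$, so it is free
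of rank $2$ over $k[\Delta]$. Lifting a basis gives a surjection $\Lambda^2\to\CC^\alpha$ between
free $\OO[[S]]$-modules of equal rank, which is an isomorphism.
\end{proof}

Let $R$ be the projection of $N=\FF c_1\oplus\FF c_2$ onto $\CC^\alpha$ which deletes the negative
powers of $S$. It induces a truncation of $N_n$.

\begin{lem}\label{zero}
On $N_n$ we have $\sum_i\Tr(e_i\gamma Re_i)=0$.
\end{lem}

\begin{proof}
Let $N'$ be the kernel of $R$ on $N_n$. Since $\psi u=v$ is onto, $D_n=uD_n+N_n$. By
lemma~\ref{basis}, $D_n=uD_n\oplus N'$. Let $r$ be the left inverse of $u$ which kills $N'$. Then
$ur=R$ on $N_n$, and $vr=\psi$, as one checks on both summands.

With $Q$ and $Q_1$ as in \eqref{dual}, consider the truncation $P=uQ_1r$. We have
$\psi P=vQ_1r=Qvr=Q\psi$, so $\psi P\varphi=Q$. On $N_n$ we have $vr=0$, so $P=ur=R$ there.
Lemma~\ref{lefschetz} now gives
$$\sum_i\Tr(e_i\gamma Re_i)=\Tr(\gamma(P-Q))=\Tr(\gamma(uQ_1r-Q_1))+\Tr(\gamma(Q_1-Q)).$$
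The two terms vanish by lemma~\ref{conj} and \eqref{dual}.
\end{proof}

\begin{prop}\label{isotropic}
If $\alpha$ is generic, then $\langle\CC^\alpha,\CC^\alpha\rangle=0$.
\end{prop}

\begin{proof}
Let $\ell:\FF\to\OO$ take the coefficient of $S^{-1}$, and then the coefficient of $1\in\Delta$.
The pairing $\ell(\lambda\mu)$ identifies $\FF$ with its continuous $\OO$-dual, and $\Lambda$ is its
own orthogonal. By \eqref{form} and continuity, every element of $\FF$ is self-adjoint for
$\langle\ ,\ \rangle$. Skew-symmetry then gives $\langle\lambda c_j,\mu c_j\rangle=0$, as $\OO$ has
no $2$-torsion. So there is $f\in\FF$ such that
\begin{equation}\label{f}
\langle\lambda_1c_1+\lambda_2c_2,\ \mu_1c_1+\mu_2c_2\rangle
=\ell\bigl(f(\lambda_1\mu_2-\lambda_2\mu_1)\bigr).
\end{equation}
It is a unit, since the form is perfect on $N_1$. We have to show that $f\in\Lambda$.

Formula \eqref{f} gives $R^*=f^{-1}(1-R)f$, that is,
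$$R+R^*-1=f^{-1}\{f,R\}.$$
We multiply by $\gamma$ and compute the trace of each side on $N_n$. For the left side, insert
$1=\sum e_i$ and use $e_i\gamma e_i=0$. By \eqref{form},
$$\Tr(e_i\gamma R^*e_i)=\Tr(e_{1/i}R\gamma e_{1/i})=\Tr(e_{a/i}\gamma Re_{a/i}).$$
So the trace of the left side is $2\sum_i\Tr(e_i\gamma Re_i)$, which is zero by lemma~\ref{zero}.

For the right side, write $f=\sum f_lS^l$ and $\gamma f^{-1}=\sum g_lS^l$ with coefficients in
$A[\Delta]$. The diagonal block of $\gamma f^{-1}\{f,R\}$ on $A[\Delta]S^jc_1$, or on
$A[\Delta]S^jc_2$, is multiplication by
$\sum_lg_{-l}f_l(\mathbf 1_{j\geq0}-\mathbf 1_{j+l\geq0})$. Summing over $j$ gives
$-\sum_llg_{-l}f_l$. The trace is therefore $-2|\Delta|\,\ell(\gamma f'/f)$, where $f'=df/dS$.

As $n$ is arbitrary, $\ell(\gamma f'/f)=0$ in $\OO$. This holds for every $\gamma\neq1$, and these
elements span a dense submodule of $\Lambda$. Hence $f'/f\in\Lambda$.

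It is enough to check that $f$ has no polar part after applying each character of $\Delta$. Its
image is then a unit of the $p$-adic completion of $\OO((S))$. By Weierstrass factorization it equals
$S^df_+f_-$, where $f_+\in\OO[[S]]^\times$, and $f_--1$ is divisible by $\varpi$ and involves only
negative powers of $S$. The polar part of the logarithmic derivative is $d/S+f_-'/f_-$, and
$f_-'/f_-$ involves only powers $\leq-2$. So $d=0$ and $f_-'=0$. Since $\OO$ has characteristic
zero, $f_-=1$.
\end{proof}

\subsection{Proof of theorem \ref{stable}}\label{end}

It suffices to prove that $D_n^\natural\boxtimes_\delta\PP$ is $G$-stable for each $n$. Fix $n$, and
let $X$ be the locally compact module $D_n\boxtimes_\delta\PP$. Choose $j\geq3c$ so large that
$M=M_j$ is orthogonal, for $[\ ,\ ]$, to itself and to $D_n^{\rm nr}$.

\begin{lem}\label{orth}
We have $[t^mM,M]=[wt^mM,M]=0$ for all $m\in\mathbb Z$.
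\end{lem}

\begin{proof}
The first equality follows from $\varphi(M)\subset M$ and the equivariance of the pairing. For the
second, note that the orthogonal of $\bigcup_h\ker\psi^h$ in $D_n$ is $D_n^{\rm nr}$. So the closure
of this union contains the open submodule $M$, and it suffices to show that $[wt^{-m}x,y]=0$ when
$x,y\in M$ are killed by a power of $\psi$.

Such elements are finite sums $x=\sum_h\varphi^hx_h$ and $y=\sum_l\varphi^ly_l$ with
$x_h,y_l\in N_n$. The section $wt^{h-m}x_h$ is supported on $p^{m-h}\zp^\times$, and
$wt^{-l}=\delta(p)^{-l}t^lw$ on $X$. Hence
$[wt^{-m}x,y]=\sum_{h+l=m}\langle x_h,y_l\rangle$, and so
\begin{equation}\label{poly}
\sum_m\alpha^{-m}[wt^{-m}x,y]=\Bigl\langle\sum_h\alpha^{-h}x_h,\ \sum_l\alpha^{-l}y_l\Bigr\rangle.
\end{equation}
Now $\sum_h\alpha^{-h}x_h$ is congruent to $x$ modulo $uD_n$, and $x\in M=uM$. So this sum lies in
$uD_n\cap N_n$, and the same holds for $y$. By lemma~\ref{basis} and proposition~\ref{isotropic},
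\eqref{poly} vanishes for generic $\alpha$.

This remains true over any finite unramified extension of $L$. The kernels of $u$ and $u'$
mod $\varpi$ lie in the finite dimensional space $D_1^{\rm nr}\otimes_k\bar k$, so genericity
excludes only finitely many residues in $\bar k^\times$. Thus the Laurent polynomial \eqref{poly}
vanishes at arbitrarily many units with distinct residues. By Vandermonde, its coefficients are zero.
\end{proof}

\begin{lem}\label{compact}
$X$ contains a compact open $G$-stable submodule $Y$.
\end{lem}

\begin{proof}
The Iwahori subgroup $I$ of matrices in $K$ which are upper triangular mod $p$ preserves $\zp$, and
hence $D_n$. It is compact, so $M$ contains an $I$-stable open submodule $U$. The group $G$ is the
union of the sets $ZIt^mI$ and $ZIwt^mI$. By lemma~\ref{orth}, $[gU,U]=0$ for all $g\in G$. Thus
$Y=\sum_ggU$ is contained in $Y^\perp$. It contains $U\oplus wtU$, so it is open and closed, and
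$Y^\perp$ is compact. Hence $Y$ is compact.
\end{proof}

The rest of the argument is of a kind familiar from \cite{Co2,CD}. Put
$Y'=D_n^\natural\boxtimes_\delta\PP$. We first check that $Y'$ is compact and open. The map
$$q:X\to\varprojlim_\psi D_n,\qquad z\mapsto(\Res_{\zp}t^mz)_{m\geq0},$$
has finite kernel $wD_n^{\rm nr}$. The module $Y_0=\Res_{\zp}Y$ is a compact open
$\OO[[T]]$-submodule of $D_n$ with $\psi Y_0=Y_0$. So it contains $D_n^\natural$, with finite index.
The compact module $q(Y)$ projects onto $Y_0$ in each coordinate, so it equals
$\varprojlim_\psi Y_0$. It therefore contains $\varprojlim_\psi D_n^\natural$, with finite index.
Consequently the closed module $Y'=q^{-1}(\varprojlim_\psi D_n^\natural)$ lies in $Y+\ker q$, and
meets $Y$ in a subgroup of finite index. So it is compact and open.

Since $Y'$ is $B$-stable and $G=KB$, the module $Y''=\sum_{g\in K}gY'$ is $G$-stable. The sum has
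only finitely many distinct terms, so $Y''/Y'$ is finite. The set
$H=\{g\in G:(g-1)Y''\subset Y'\}$ is an open subgroup of $G$ which preserves $Y'$. It contains
$\mat1{\qp}01$, because a divisible group acts trivially on a finite module. An open subgroup with
this property contains $G'$. As $G=BG'$, the module $Y'$ is $G$-stable.\qed

\subsection{Proof of theorem \ref{main}}

By Schur's lemma and theorem~\ref{inj}, the first assertion holds, and the map induced by $\VV$ is
well defined and injective. Let $V$ be absolutely irreducible of dimension $2$, and let $D$ be the
$(\varphi,\Gamma)$-module of a Galois stable lattice in $V$. Theorem~\ref{stable} and
proposition~\ref{compatible} give an object of $\Rep_L(\varepsilon^{-1}\det V)$ with image $V$. It
has finite length, so one of its irreducible subquotients $\Pi$ satisfies $\VV(\Pi)\cong V$.

Let $L'/L$ be finite. Over $L$, the representation $\Pi\otimes_LL'$ is a sum of copies of $\Pi$, so
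none of its nonzero subquotients is killed by $\VV$. Since $V\otimes_LL'$ is irreducible, so is
$\Pi\otimes_LL'$. Thus $\Pi$ is absolutely irreducible, and it is non-ordinary by
theorem~\ref{inj}(ii).\qed

\end{document}
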